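\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bB}{\mathbb B}
\newcommand{\bH}{\mathbb H}
\newcommand{\cH}{\mathscr H}
\newcommand{\cB}{\mathscr B}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\VMO}{\mathrm{VMO}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Poisson kernels and bi-Lipschitz parameterizations]{Continuous Poisson kernels on chord-arc surfaces with no bi-Lipschitz parameterization}
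\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq2$ and $\ve>0$ we construct a domain $\Omega\subseteq\bR^{d+1}$ whose harmonic measure is $k\,\cH^d|_{\pa\Omega}$ with $k$ continuous and $|k-1|<\ve$, whose boundary is a chord-arc surface with small and vanishing constant, and such that no open piece of $\pa\Omega$ has a bi-Lipschitz embedding into $\bR^d$. In particular, Semmes' question of whether chord-arc surfaces with small constant admit bi-Lipschitz parameterizations has a negative answer in every dimension $d\geq 2$. We show that the answer remains negative for graphs of functions with gradient in $\VMO$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

If the harmonic measure $\omega$ of a domain $\Omega\subseteq\bR^{d+1}$ is very close to surface measure, must $\pa\Omega$ be a bi-Lipschitz copy of $\bR^d$?

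Such copies are the basic examples of sets of absolute continuity. Wu \cite{Wu86} proved that, if $\Omega$ has exterior corkscrews, then $\omega\ll\cH^d$ on the part of $\pa\Omega$ lying in a bi-Lipschitz sphere. David and Jerison \cite{DJ90} and Semmes \cite{Se90} proved that $\omega$ is an $A_\infty$ weight in chord-arc domains, that is, in nontangentially accessible (NTA) domains with Ahlfors regular boundary. Azzam \cite{Az16} showed that in any NTA domain, $\omega\ll\cH^d$ on each subset of the boundary that has a bi-Lipschitz embedding into an Ahlfors $d$-regular space.

There is also a converse. By \cite{AHM16}, if $\cH^d(E)<\infty$ and $\omega|_E\ll\cH^d$, then countably many Lipschitz graphs cover $\omega$-almost all of $E$. See \cite{AHM20} for the quantitative theory and \cite{Tol26} for a survey. These results discard part of the boundary. For chord-arc curves in the plane nothing needs to be discarded, since arc length is a bi-Lipschitz parameterization. The best candidates for the same behavior in higher dimensions are the following surfaces, introduced by Semmes \cite{Se91a,Se91b}.

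\begin{definition}\label{d:ca}
Let $\Omega\subseteq\bR^{d+1}$ be an open set such that $\sigma=\cH^d|_{\pa\Omega}$ is locally finite and $\nabla 1_\Omega=\nu\sigma$ with $|\nu|=1$. For $X\in\pa\Omega$, $r>0$ and a unit vector $n$, let $\Theta_\Omega(X,r,n)$ be the least $\delta\geq0$ such that each $Y\in B(X,r)$ lies in $\Omega$ if $(Y-X)\cdot n>\delta r$, and lies outside $\Omega$ if $(Y-X)\cdot n<-\delta r$. Set
\[
\gamma_\Omega(X,r)=\inf_n\Big(\Theta_\Omega(X,r,n)+r^{-d}\int_{B(X,r)}|\nu-n|^2\,d\sigma\Big),
\]
\[
\gamma_\Omega(r)=\sup_{X\in\pa\Omega,\ r'\leq r}\gamma_\Omega(X,r'),\qquad \gamma(\Omega)=\sup_{r>0}\gamma_\Omega(r).
\]
We call $\Omega$ {\it $\ve$-chord-arc} if $\gamma(\Omega)<\ve$, and say that it has {\it vanishing constant} if $\gamma_\Omega(r)\to0$ as $r\to0$.
\end{definition}

Up to a change of $\ve$, this is Semmes' notion of a chord-arc surface with small constant. When $\ve$ is small, the bound on $\Theta_\Omega$ alone makes $\Omega$ connected and NTA (see \cite{KT97}). Moreover $\sigma(B(X,r))=(1+O(\ve))w_dr^d$, where $w_d$ is the volume of the unit ball of $\bR^d$.

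For these domains the Poisson kernel $k=d\omega/d\sigma$ is known to reflect the geometry very accurately. If $\log k$ is H\"older continuous, then $\pa\Omega$ is locally a $C^{1,\alpha}$ graph, by work of Alt and Caffarelli \cite{AC81} and Jerison \cite{Je90}. Kenig and Toro \cite{KT97,KT99,KT03} proved that $\log k$ is locally in $\VMO$ exactly when $\nu$ is. Between these two results lies the case of a continuous kernel, where the boundary need not be $C^1$ \cite{Je90}. The natural substitute for $C^1$ regularity is the subject of a question going back to \cite{Se91b}.

\begin{question}[Semmes]\label{q}
If $\ve$ is small enough, does the boundary of an $\ve$-chord-arc domain admit a bi-Lipschitz parameterization by $\bR^d$, at least locally?
\end{question}

Semmes found parameterizations that are bi-H\"older with exponent close to one and, when $d=2$, quasisymmetric ones. The answer is positive under several stronger hypotheses:
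\begin{itemize}
\item for surfaces with square integrable second fundamental form, such as graphs of functions in $W^{2,2}(\bR^2)$, by Toro \cite{To94} and M\"uller and \v Sver\'ak \cite{MS95};
\item for two-dimensional varifolds under Allard's condition with $L^2$ mean curvature, by Bi and Zhou \cite{BZ22};
\item when the squares of the flatness coefficients have a uniformly bounded sum over all scales, by Toro \cite{To95} and David and Toro \cite{DT12}.
\end{itemize}
In the other direction, Semmes \cite{Se96}, Laakso \cite{La02} and Bishop \cite{Bi07} constructed Ahlfors regular, locally linearly contractible spaces with no bi-Lipschitz parameterization. The closest of these to the present work is Bishop's, which is a surface in $\bR^3$. To our knowledge, none of these constructions has been carried out with a small chord-arc constant or with any control of harmonic measure, and Question \ref{q} has remained open.

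\subsection{Main results}

Write points of $\bR^{d+1}$ as $(y,t)$ with $y\in\bR^d$. Our domains will be regular for the Dirichlet problem and will satisfy
\begin{equation}\label{e:slab}
\{t>T\}\subseteq\Omega\subseteq\{t>-T\}\quad\text{for some }T.
\end{equation}
Bounded subharmonic functions on such a domain obey the maximum principle. Hence there is a unique harmonic function $u_\Omega$ on $\Omega$ that vanishes continuously on $\pa\Omega$ and for which $u_\Omega-t$ is bounded. We extend it by zero. The measure $\omega=\Delta u_\Omega$ is {\it harmonic measure with pole at infinity}, and its density $k_\Omega$ with respect to $\sigma$ is the {\it Poisson kernel}.

An {\it $L$-embedding} of a set $S\subseteq\bR^{d+1}$ is a map $\phi:S\to\bR^d$ such that
\[
L^{-1}|X-Y|\leq|\phi(X)-\phi(Y)|\leq L|X-Y|\quad\text{for all }X,Y\in S.
\]

\begin{theorem}\label{t:main}
For every $d\geq2$ and $\ve>0$ there is a domain $\Omega\subseteq\bR^{d+1}$ satisfying \eqref{e:slab} such that
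\begin{enumerate}
\item $\Omega$ is $\ve$-chord-arc with vanishing constant,
\item $\omega=k\,\cH^d|_{\pa\Omega}$, where $k$ is continuous and $|k-1|<\ve$,
\item no nonempty relatively open subset of $\pa\Omega$ has an $L$-embedding, for any $L$.
\end{enumerate}
\end{theorem}

So Question \ref{q} has a negative answer, and continuity of the Poisson kernel does not help. Bi-Lipschitz maps extend to closures, so Baire's theorem gives the following consequence. It shows that the exceptional set in the rectifiability theorem of \cite{AHM16} is needed even when $\omega$ and $\sigma$ almost coincide.

\begin{corollary}
The boundary in Theorem \ref{t:main} cannot be covered by countably many bi-Lipschitz images of subsets of $\bR^d$.
\end{corollary}

Semmes worked with smooth surfaces and asked for estimates that do not depend on the smoothness. The next theorem answers that form of the question, and Theorem \ref{t:main} is deduced from it. Let $\bH=\{t>0\}$ and let $\bB$ be the open unit ball of $\bR^{d+1}$.

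\begin{theorem}\label{t:block}
For every $d\geq2$, $\ve>0$ and $L\geq2$ there is a smooth domain $\Omega$, the image of $\bH$ under a diffeomorphism with compact support in $\bB$, such that $\gamma(\Omega)<\ve$, $\sup|\log k_\Omega|<\ve$, and $\pa\Omega\cap\bB$ has no $L$-embedding.
\end{theorem}

One might hope that graphs behave better. Domains above graphs with $\BMO$ gradient were among the first examples of NTA domains \cite{JK82}, and their chord-arc constant is small when the $\BMO$ norm is small (see \cite{HMT10}). Since the gradient of a function in $W^{2,2}(\bR^2)$ is in $\VMO$, they are also the obvious setting for an extension of Toro's theorem. No such extension holds.

\begin{theorem}\label{t:graph}
For every $d\geq2$ and $\ve>0$ there is a continuous function $f:\bR^d\to\bR$ with $\nabla f\in\VMO$ and $\|\nabla f\|_{\BMO}<\ve$ such that no nonempty relatively open subset of its graph has an $L$-embedding, for any $L$.
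\end{theorem}

The quantitative form of this theorem is sharp. The graph of any $M$-Lipschitz function has a $(1+M^2)^{1/4}$-embedding, namely a multiple of the projection. Proposition \ref{p:graph} shows that this bound is optimal up to an absolute factor, however small $\|\nabla f\|_{\BMO}$ is.

We do not decide whether chord-arc surfaces with small constant have quasisymmetric parameterizations when $d\geq3$. Nor do we find the optimal modulus of continuity of $k$ that forces a bi-Lipschitz parameterization.

\subsection{Outline}

Section \ref{s:prelim} contains two facts about the Poisson kernels of smooth domains. In Section \ref{s:limits} we study limits of parameterizations. Fine wrinkles in a surface force every parameterization to stretch by a definite extra factor. On the other hand, ignoring the stretching inside sparse holes of relative size $h$ loses only a factor $1+o(h^d)$, although the holes fill a proportion $h^d$ of the surface.

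The idea that curves in the parameter space can be steered cheaply around sparse holes is due to Bishop \cite{Bi07}. The scheme of increasing the stretching at each new scale goes back to Burago and Kleiner \cite{BK98} and McMullen \cite{Mc98}. Changing a Poisson kernel by adding many small bumps to the boundary is a technique of Wolff \cite{Wo95} and of Lewis and Vogel \cite{LV91}.

The difficulty in Theorem \ref{t:block} is that wrinkles add area, so repeated wrinkling drives the Poisson kernel away from $1$. In Section \ref{s:perturb} we build a periodic array of bumps of relative size $h$ that changes $\log k$ away from the bumps by an amount comparable to $h^d$, with whichever sign we wish. Treating the bumps as holes costs only $o(h^d)$, so the kernel can be repaired at negligible cost. In Section \ref{s:block} we keep track of both effects with one weighted functional and prove Theorem \ref{t:block}. Sections \ref{s:main} and \ref{s:graph} prove Theorems \ref{t:main} and \ref{t:graph}. The last of these uses only Section \ref{s:limits}. The estimates for the periodic array are in the appendix.

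\section{Notation and preliminaries on harmonic measure}\label{s:prelim}

Throughout, $d\geq2$, balls are open, $|Dg|$ is the operator norm, and $\nu$ is the inner normal. A set is {\it $\lambda$-separated} if its distinct points are at distance at least $\lambda$. We put
\[
\Theta(\Omega)=\sup_{X,r}\inf_n\Theta_\Omega(X,r,n),\qquad d'=d+\frac1{d+2}.
\]
All that will matter about $d'$ is that $d'>d$. We use the notation $u_\Omega$ and $k_\Omega$ also for rotated copies of domains satisfying \eqref{e:slab}. If $\pa\Omega$ is smooth, then $k_\Omega=|\nabla u_\Omega|>0$ on $\pa\Omega$.

\begin{definition}
A {\it model domain} is the image of $\bH$ under a smooth diffeomorphism of $\bR^{d+1}$ that equals the identity outside a compact set. It is a {\it block} if the compact set can be taken inside $\bB$.
\end{definition}

In a model domain, the odd reflection of $u_\Omega-t$ is bounded and harmonic outside a ball. Thus $\nabla u_\Omega\to e_{d+1}$ at infinity in $\overline\Omega$. Since $|\nabla u_\Omega|$ is bounded and subharmonic,
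\begin{equation}\label{e:grad}
|\nabla u_\Omega|\leq\sup k_\Omega\quad\text{in }\Omega.
\end{equation}

\begin{lemma}\label{l:stab}
Let $\Omega$ and $\Omega_j$ be model domains that coincide outside a fixed compact set. Suppose that $\Omega_j\triangle\Omega$ lies within distance $O(\lambda_j)$ of $\pa\Omega$, where $\lambda_j\to0$. Then $\|u_{\Omega_j}-u_\Omega\|_\infty=O(\lambda_j)$, and the following hold for $X_j\in\pa\Omega_j$.
\begin{enumerate}
\item If $|X_j|\to\infty$, then $k_{\Omega_j}(X_j)$ and $k_\Omega(X_j)$ both tend to $1$.
\item If $X_j\to X$ and $(\Omega_j-X_j)/\lambda_j$ converges smoothly on compact sets to a domain $\Omega_\infty$, then $k_{\Omega_j}(X_j)\to k_\Omega(X)k_{\Omega_\infty}(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u=u_\Omega$ and $u_j=u_{\Omega_j}$. The function $u$ is subharmonic and is $O(\lambda_j)$ outside $\Omega_j$, so $u\leq u_j+O(\lambda_j)$. For the reverse bound, let $\Omega^+\supseteq\Omega_j$ be the $C\lambda_j$-neighborhood of $\Omega$. For large $j$ it satisfies an exterior ball condition with a fixed radius. The usual barrier gives $u_{\Omega^+}=O(\lambda_j)$ outside $\Omega$, and hence $u_j\leq u_{\Omega^+}\leq u+O(\lambda_j)$.

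Part (1) follows from the reflection argument above, which is now uniform in $j$. For (2), rotate so that $\nu(X)=e_{d+1}$. Then $\Omega_\infty$ satisfies \eqref{e:slab}. Let $v_j(Y)=u_j(X_j+\lambda_jY)/\lambda_j$. Since $u$ is smooth up to $\pa\Omega$, there is a constant $C$ such that, on each compact set, $|v_j-k_\Omega(X)\max(t,0)|\leq C$ for large $j$. By the boundary Schauder estimates, every subsequence of $v_j$ has a further subsequence converging locally in $C^1$ up to the boundary. The limit is harmonic in $\Omega_\infty$, vanishes on $\pa\Omega_\infty$, and differs from $k_\Omega(X)t$ by a bounded function. It therefore equals $k_\Omega(X)u_{\Omega_\infty}$.
\end{proof}

The next lemma lets us ignore surface area during the main construction.

\begin{lemma}\label{l:area}
If $\eta$ is small and $\Omega$ is a model domain with $\Theta(\Omega)<\eta$ and $|\log k_\Omega|\leq2\eta$, then $\gamma(\Omega)\leq C\eta$, where $C=C(d)$.
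\end{lemma}

\begin{proof}
Given $X\in\pa\Omega$ and $r>0$, choose $n$ with $\Theta_\Omega(X,2r,n)<\eta$. Let $Z$ be the cylinder centered at $X$ with axis $n$, radius $r$ and height $6\eta r$. Its top is in $\Omega$, its bottom is outside $\overline\Omega$, and it contains $\pa\Omega\cap B(X,r)$. Apply the divergence theorem in $\Omega\cap Z$ to the fields $n$ and $\nabla u_\Omega$. Using \eqref{e:grad}, we get
\[
\int_Z\nu\cdot n\,d\sigma=w_dr^d,\qquad e^{-2\eta}\sigma(Z)\leq\int_Zk_\Omega\,d\sigma\leq e^{2\eta}(w_d+C\eta)r^d.
\]
Hence $\int_Z|\nu-n|^2\,d\sigma=2(\sigma(Z)-w_dr^d)\leq C\eta r^d$.
\end{proof}

\section{Holes, wrinkles, and limits of parameterizations}\label{s:limits}

If $U$ is a relatively open subset of a smooth hypersurface and $\phi$ is an $L$-embedding of $U$, then $\phi(U)$ is open by invariance of domain. We always write $g=\phi^{-1}$ and $g_j=\phi_j^{-1}$. At almost every point of $\phi(U)$, all singular values of $Dg$ lie in $[L^{-1},L]$.

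\begin{lemma}\label{l:compact}
Let $U\subseteq\bR^{d+1}$ be bounded, let $T_j:U\to\bR^{d+1}$ converge uniformly to the identity, and let $\phi_j$ be an $L$-embedding of $T_j(U)$. After translating the $\phi_j$ and passing to a subsequence, $\phi_j\circ T_j$ converges uniformly to an $L$-embedding $\phi$ of $U$.

Suppose also that $U$ is a relatively open subset of a smooth hypersurface and that the $T_j$ are continuous. Let $Q\subseteq U$ be relatively open and let $O$ be a ball with $\overline O\subseteq\phi(Q)$. Then for large $j$ and $y\in O$ we can write $g_j(y)=T_j(x_j(y))$ with $x_j(y)\in Q$, and both $x_j$ and $g_j$ converge to $g$ uniformly on $O$.
\end{lemma}

\begin{proof}
Extend the $\phi_j$ to $L$-Lipschitz maps on $\bR^{d+1}$ by Kirszbraun's theorem and apply the Arzel\`a--Ascoli theorem. This gives the first part.

For the second, take a concentric ball $O'\supseteq\overline O$ with $\overline{O'}\subseteq\phi(Q)$. The continuous maps $F_j=\phi_j\circ T_j\circ g$ converge uniformly to the identity on $\overline{O'}$. For large $j$ and $y\in O$, Brouwer's theorem gives a fixed point $z\in\overline{O'}$ of $z\mapsto y+z-F_j(z)$. Then $F_j(z)=y$ and $|z-y|\to0$ uniformly, so we may take $x_j(y)=g(z)$.
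\end{proof}

The first part has the following immediate consequence.

\begin{corollary}\label{c:open}
If a bounded set $U$ has no $L$-embedding, there is $\tau>0$ such that no set whose closed $\tau$-neighborhood contains $U$ has an $L$-embedding.
\end{corollary}

We now come to the estimate for holes. We allow each hole a decaying tail, because the perturbations of the Poisson kernel in Section \ref{s:perturb} are not compactly supported. This lemma is false when $d=1$.

\begin{lemma}\label{l:holes}
There are $\rho_0,C>0$ depending only on $d$ with the following property. Let $O\subseteq\bR^d$ be a ball and let $q_j:O\to\bR^N$ be uniformly Lipschitz maps converging uniformly to $q$. Let $Z_j\subseteq\bR^d$ be $\lambda_j$-separated, where $\lambda_j\to0$. If $0<\rho<\rho_0$ and
\begin{equation}\label{e:holes}
|Dq_j(y)|\leq m\bigg(1+\Big(\frac{\rho\lambda_j}{\dist(y,Z_j)}\Big)^{d+1}\bigg)\quad\text{for a.e. }y\in O,
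\end{equation}
then $|Dq|\leq m(1+C\rho^{d'})$ almost everywhere in $O$.
\end{lemma}

\begin{proof}
Put $R=\rho^{(d+1)/(d+2)}$ and take $\rho_0$ so small that $R<1/10$. Note that
\begin{equation}\label{e:R}
R^{d+1}=\rho^{d+1}/R=\rho^{d'}.
\end{equation}
Fix $j$ and measure lengths in units of $\lambda_j$, so that the balls $B_z=B(z,1/2)$, $z\in Z_j$, are disjoint. The right side of \eqref{e:holes} is continuous off $Z_j$. Its integral along any polygonal path in $O\setminus Z_j$ therefore bounds the increment of $q_j$ along that path.

Let $I=[y,y+le]$ be a segment far from $\pa O$ in these units, with $|e|=1$ and $l>2$. Shorten it by at most $1$ at each end so that its endpoints lie in no $B_z$. For each $B_z$ that it meets, let $a_z$ be the distance from $z$ to the line containing $I$, attained at $p$. If $a_z\leq R$, choose a unit vector $v\perp e$ and replace $[p-e/4,p+e/4]$ by the broken line through $p+4Rv$. The broken line lies in $B_z$ and adds at most $64R^2$ to the length. Its distance from $p$ is
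\[
4R(1+256R^2)^{-1/2}>2R,
\]
so its distance from $z$ exceeds $R$.

Inside $B_z$, the resulting path consists of at most four segments, each at distance at least $\max(a_z,R)$ from $z$. The integral of $|\cdot-z|^{-d-1}$ over a segment at distance at least $a$ from $z$ is at most $Ca^{-d}$. Outside the balls $B_z$ we have $\dist(\cdot,Z_j)\geq1/2$. Consequently
\[
|q_j(y+le)-q_j(y)|\leq 2\operatorname{Lip}(q_j)+ml\big(1+(2\rho)^{d+1}\big)+Cm\sum_{z:\,B_z\cap I\neq\emptyset}\psi(a_z),
\]
where $\psi(a)=R^21_{\{a\leq R\}}+\rho^{d+1}\max(a,R)^{-d}$. By \eqref{e:R},
\[
\int_{\bR^{d-1}}\psi(|x|)\,dx\leq C\rho^{d'}.
\]
Average over $y$ in a $(d-1)$-dimensional disk of radius $r\geq1$ perpendicular to $e$. At most $Clr^{d-1}$ points $z$ occur, so the average of the sum is at most $Cl\rho^{d'}$.

Now return to the original units, with the disk and the length $l$ fixed. The first term on the right becomes $O(\lambda_j)$. Letting $j\to\infty$ and then shrinking the disk to its center $y$ gives $|q(y+le)-q(y)|\leq ml(1+C\rho^{d'})$.
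\end{proof}

\begin{lemma}\label{l:wrinkles}
Let $O\subseteq\bR^d$ be a ball and let $g_j:O\to\bR^{d+1}$ be $m$-Lipschitz maps converging uniformly to $g$. Let $\nu_j$ be unit vector fields on $O$, orthogonal to the range of $Dg_j$ almost everywhere. Suppose there are $\kappa\in(0,1)$ and $\lambda_j\to0$ such that, for every unit vector $v$, each ball of radius $\lambda_j$ in $O$ contains a ball of radius $\kappa\lambda_j$ on which $|v\cdot\nu_j|\geq\kappa$. Then $|Dg|\leq m(1-c\kappa^{d+2})$ almost everywhere, where $c=c(d)>0$.
\end{lemma}

\begin{proof}
For unit vectors $e\in\bR^d$ and $v\in\bR^{d+1}$,
\[
v\cdot\pa_eg_j\leq m\sqrt{1-(v\cdot\nu_j)^2}\leq m\big(1-\tfrac12(v\cdot\nu_j)^2\big).
\]
In any fixed ball of $O$, the set $\{|v\cdot\nu_j|\geq\kappa\}$ has relative measure at least $c\kappa^d$ for large $j$. Since $\pa_eg_j\to\pa_eg$ weakly, the mean of $v\cdot\pa_eg$ over that ball is at most $m(1-c\kappa^{d+2}/2)$. As the ball, $e$ and $v$ are arbitrary, the lemma follows.
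\end{proof}

\section{The domains $\Omega_\lambda$}\label{s:perturb}

We first describe the periodic array of bumps. Call a $d\times d$ matrix $A$ {\it admissible} if $|v|/2\leq|Av|\leq|v|$ for all $v$. For $0<h\leq1$ and $\theta\in\bR^d$ put
\[
b_h(\theta)=\Big(\frac{h}{h+\dist(\theta,\bZ^d)}\Big)^{d+1}\leq1.
\]

\begin{lemma}\label{l:cell}
There are $s_*>0$ and $C_0\geq1$, depending only on $d$, and $\bZ^d$-periodic functions $\Phi=\Phi_{A,s,h}:\bR^d\to[-1,1]$, defined for admissible $A$, $|s|\leq s_*$ and $0<h\leq1$ and smooth in $(A,s,\theta)$, with the following properties. Let $K_{A,s,h}(\theta)$ be the Poisson kernel of $\{(y,t):t>\Phi(Ay)\}$ at the point $(A^{-1}\theta,\Phi(\theta))$.
\begin{enumerate}
\item $\Phi=0$ if $s=0$, and $|\nabla\Phi|\leq C_0|s|$.
\item $|\log K_{A,s,h}|\leq C_0|s|$, and
\begin{equation}\label{e:push}
|\log K_{A,s,h}+sh^d|\leq C_0|s|\,b_h.
\end{equation}
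\item If $s\neq0$, no nonzero vector is tangent to the graph $\{t=\Phi(Ay)\}$ at all of its points.
\end{enumerate}
\end{lemma}

The proof is in the appendix. Note that $b_h$ is much smaller than $h^d$ away from the lattice when $h$ is small.

Now let $\Omega$ be a block and $U=\pa\Omega\cap\bB$. A {\it patch} is a relatively open set $P\Subset U$, diffeomorphic to a ball, on which the orthogonal projection $\Pi$ onto some hyperplane is a chart and satisfies $|\Pi(x)-\Pi(x')|\geq|x-x'|/2$. We identify that hyperplane with $\bR^d$. In a smooth orthonormal frame on $P$, the derivative $A_x=D\Pi(x)$ is an admissible matrix.

Suppose we are given finitely many disjoint patches and, on each of them, a number $h\in(0,1]$ and a function $s\in C_c^\infty(P)$ with $|s|\leq s_0\leq s_*$. Define $T_\lambda:\pa\Omega\to\bR^{d+1}$ to be the identity outside the patches, and
\[
T_\lambda(x)=x+\lambda\,\Phi_{A_x,s(x),h}\big(\Pi(x)/\lambda\big)\,\nu(x)\quad\text{for }x\in P.
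\]
For small $\lambda$, the image of $T_\lambda$ is a normal graph over $\pa\Omega$ of height at most $\lambda$. It bounds a block $\Omega_\lambda$ with $\pa\Omega_\lambda\cap\bB=T_\lambda(U)$. The derivative of $T_\lambda$ differs from that of the inclusion by at most $C_0s_0+O(\lambda)$. We assume $C_0s_0\leq1/10$, so that $T_\lambda$ is $2$-bi-Lipschitz for small $\lambda$.

\begin{lemma}\label{l:implant}
The following hold as $\lambda\to0$.
\begin{enumerate}
\item Uniformly in $x\in\pa\Omega$,
\[
\log k_{\Omega_\lambda}(T_\lambda x)=\log k_\Omega(x)+\log K_{A_x,s(x),h}\big(\Pi(x)/\lambda\big)+o(1),
\]
where the middle term on the right is omitted outside the patches.
\item $\limsup\Theta(\Omega_\lambda)\leq\max\{\Theta(\Omega),C_0s_0\}$.
\item There are $\kappa\in(0,1)$ and $C_1\geq1$, depending only on $d$ and $s_0$, such that the following holds for small $\lambda$. If $x$ lies in a patch with $h=1$, $s(x)=s_0$, and $v$ is a unit vector, then there is $X\in\pa\Omega_\lambda$ with $|X-T_\lambda x|\leq C_1\lambda$ such that the normal of $\pa\Omega_\lambda$ satisfies $|v\cdot\nu|\geq\kappa$ in $B(X,\kappa\lambda)$.
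\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to check each statement along a subsequence of arbitrary sequences $\lambda_j\to0$ and $x_j\in\pa\Omega$. Suppose that $x_j\to x\in P$ and $\Pi(x_j)/\lambda_j\to\theta$ modulo $\bZ^d$. In the frame at $x$, the domains $(\Omega_{\lambda_j}-T_{\lambda_j}x_j)/\lambda_j$ converge smoothly on compact sets to
\begin{equation}\label{e:blow}
\{(y,t):t>\Phi(\theta+A_xy)-\Phi(\theta)\},\qquad\Phi=\Phi_{A_x,s(x),h}.
\end{equation}
If instead $x_j$ tends to infinity or to a point outside the patches, the limit is a half-space. So (1) follows from Lemma \ref{l:stab}.

For (2), consider radii $r_j$. If $r_j/\lambda_j$ is bounded, use the blow-up just described, whose boundary is a $C_0s_0$-Lipschitz graph. If $r_j/\lambda_j\to\infty$, use that $\Omega_{\lambda_j}\triangle\Omega$ lies within distance $\lambda_j$ of $\pa\Omega$. This gives
\[
\Theta_{\Omega_{\lambda_j}}(T_{\lambda_j}x_j,r_j,n)\leq\Theta_\Omega(x_j,r_j+3\lambda_j,n)+O(\lambda_j/r_j).
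\]

For (3), use Lemma \ref{l:cell}(3) and the compactness of the set of pairs $(A,v)$. They give $\kappa>0$ such that each graph $\{t=\Phi_{A,s_0,1}(Ay)\}$ has a point within distance $2\kappa$ of which $|v\cdot\nu|\geq2\kappa$. By periodicity there is such a point within a bounded distance of any point of the graph. Now use the convergence to \eqref{e:blow}.
\end{proof}

\section{The proof of Theorem \ref{t:block}}\label{s:block}

Fix $L\geq2$ and a small $\eta>0$, and put $s_0=\eta/(16C_0)$. We may assume $s_0\leq s_*$. Call a block $\Omega$ {\it good} if
\[
\Theta(\Omega)<\eta\quad\text{and}\quad\sup|\log k_\Omega|<2\eta.
\]
By Lemma \ref{l:area}, it is enough to find a good block such that $U=\pa\Omega\cap\bB$ has no $L$-embedding.

Let $\kappa$ and $C_1$ be as in Lemma \ref{l:implant}, and put $\kappa'=\kappa/(L(C_1L+1))$. Define $\tau_1>0$ by $e^{-2\tau_1}=1-c(\kappa')^{d+2}$, with $c$ from Lemma \ref{l:wrinkles}. Let
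\[
V(\ell)=3\log L\cdot(\ell/\eta)^N,
\]
where the even integer $N\geq2$ is so large that $V(\eta/2)\leq\tau_1$. For a block $\Omega$ and a relatively open set $Q\subseteq U$, define
\[
m(\Omega,Q)=\inf_\phi\ \esssup_{y\in\phi(Q)}\ e^{-V(\log k_\Omega(g(y)))}|Dg(y)|,\qquad m(\Omega)=m(\Omega,U).
\]
The infimum is over all $L$-embeddings $\phi$ of $U$, and is $\infty$ if there are none. This quantity measures how much a parameterization must stretch, with a discount where the Poisson kernel is far from $1$. Clearly $m(\Omega)\leq L$ whenever it is finite, and $m(\bH)\geq1/L$. Theorem \ref{t:block} therefore follows from finitely many applications of the next lemma, starting from $\bH$.

\begin{lemma}\label{l:step}
There is $\tau=\tau(d,L,\eta)>0$ such that, for every good block $\Omega$ with $1/L\leq m(\Omega)<\infty$, there is a good block $\Omega'$ with $m(\Omega')\geq e^\tau m(\Omega)$.
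\end{lemma}

\begin{proof}
Write $m=m(\Omega)$ and $\ell=\log k_\Omega$. Put
\[
a=V'(\eta/16)>0,\qquad C_2=C_0s_0V'(2\eta),\qquad C_3=16L^2e^{C_2}.
\]
Since $d'>d$, we can fix $h_0\in(0,1)$ so small that, with the constants of Lemma \ref{l:holes},
\begin{equation}\label{e:h0}
C_3h_0<\rho_0\quad\text{and}\quad C(C_3h_0)^{d'}\leq\tau_2:=\tfrac12as_0h_0^d.
\end{equation}
Let $\tau=\min(\tau_1,\tau_2)/3$. None of these constants depends on $\Omega$.

\medskip
{\bf Choosing the patches.} The set $E=U\cap\{|\ell|<\eta\}$ is the union of the three relatively open sets
\[
E_0=E\cap\{|\ell|<\eta/4\},\qquad E_\pm=E\cap\{\pm\ell>\eta/8\}.
\]
By Vitali's theorem, $\sigma$-almost all of $E$ is covered by small surface balls $Q_1,Q_2,\dots$ with disjoint closures, each compactly contained in a patch that lies in $E_0$, $E_+$ or $E_-$.

We claim that $m(\Omega,Q_1\cup\dots\cup Q_n)\to m$. If not, there are $m'<m$ and $L$-embeddings $\phi_n$ of $U$ such that $e^{-V(\ell\circ g_n)}|Dg_n|\leq m'$ almost everywhere on $\phi_n(Q_1\cup\dots\cup Q_n)$. Let $\phi$ be a limit given by Lemma \ref{l:compact}. Since the weight is continuous, $g$ satisfies the same bound on every $\phi(Q_i)$, and so almost everywhere on $\phi(E)$. On $\phi(U\setminus E)$ we have $e^{-V(\ell\circ g)}|Dg|\leq L^{-3}L<m$. This contradicts the definition of $m$ and proves the claim.

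Fix $n$ such that $Q=Q_1\cup\dots\cup Q_n$ satisfies
\begin{equation}\label{e:core}
m(\Omega,Q)>e^{-\tau}m.
\end{equation}
Choose disjoint patches $P_i\supseteq\overline{Q_i}$, each contained in one of $E_0,E_+,E_-$, which we call its type. On each patch choose $s\in C_c^\infty(P_i)$ with $|s|\leq s_0$, and choose $h$, as follows:
\begin{itemize}
\item for type $E_0$, take $h=1$ and $s=s_0$ on $Q_i$;
\item for type $E_\pm$, take $h=h_0$ and $s=\pm s_0$ on $Q_i$.
\end{itemize}
Let $\Omega_\lambda$ be the resulting blocks. By Lemmas \ref{l:cell} and \ref{l:implant}, $\log k$ changes by at most $\eta/16+o(1)$ on $E$ and by $o(1)$ elsewhere, and $\limsup\Theta(\Omega_\lambda)<\eta$. So $\Omega_\lambda$ is good for small $\lambda$.

Suppose that the lemma fails for these blocks. Put $m'=e^\tau m$. Then there are $\lambda_j\to0$ and $L$-embeddings $\phi_j$ of $T_{\lambda_j}(U)$ such that
\begin{equation}\label{e:assume}
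|Dg_j|\leq m'e^{V(\ell_j\circ g_j)}\quad\text{a.e.},\qquad\text{where }\ell_j=\log k_{\Omega_{\lambda_j}}.
\end{equation}
Let $\phi$ be a limit given by Lemma \ref{l:compact}. We will show that
\begin{equation}\label{e:goal}
e^{-V(\ell\circ g)}|Dg|\leq e^{-3\tau}m'=e^{-2\tau}m\quad\text{a.e. on }\phi(Q),
\end{equation}
which contradicts \eqref{e:core}. Let $O$ be a ball with $\overline O\subseteq\phi(Q_i)$, and write $g_j(y)=T_{\lambda_j}(x_j(y))$ for $y\in O$ as in Lemma \ref{l:compact}.

\medskip
{\bf Patches of type $E_0$.} For large $j$ we have $|\ell_j\circ g_j|<\eta/2$ on $O$. By \eqref{e:assume} and the choice of $N$, the map $g_j$ is $m'e^{\tau_1}$-Lipschitz on $O$. Let $\nu_j(y)$ be the normal of $\pa\Omega_{\lambda_j}$ at $g_j(y)$.

Consider a ball $B(y,(C_1L+1)\lambda_j)\subseteq O$ and a unit vector $v$. Let $X$ be the point given by Lemma \ref{l:implant}(3) for $x=x_j(y)$. The ball $B(\phi_j(X),\kappa\lambda_j/L)$ lies in $B(y,(C_1L+1)\lambda_j)$, and $g_j$ maps it into $B(X,\kappa\lambda_j)$. So $|v\cdot\nu_j|\geq\kappa$ on it. Lemma \ref{l:wrinkles} now applies with $\kappa'$ and the scales $(C_1L+1)\lambda_j$. It gives $|Dg|\leq m'e^{-\tau_1}$ on $O$. Since $V\geq0$, \eqref{e:goal} holds on $O$.

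\medskip
{\bf Patches of type $E_\pm$.} As $V$ is even, the two cases are symmetric, and we treat $E_+$. Let $\delta>0$. Take $O$ so small that $V(\ell\circ g)$ stays within $\delta$ of a constant $V_O$ on $\overline O$. For $y\in O$ write $x=x_j(y)$ and $b=b_{h_0}(\Pi(x)/\lambda_j)$. By Lemma \ref{l:implant}(1) and Lemma \ref{l:cell}(2), for large $j$,
\[
0<\ell_j(g_j(y))\leq\ell(x)-s_0h_0^d+C_0s_0b+o(1).
\]
The numbers $\ell(x)$, $\ell(x)-s_0h_0^d$ and $\ell(x)-s_0h_0^d+C_0s_0b$ all lie in $[\eta/16,2\eta]$, where $a\leq V'\leq V'(2\eta)$. Therefore, for large $j$,
\[
V(\ell_j(g_j(y)))\leq V_O+2\delta-2\tau_2+C_2b.
\]
Since $0\leq b\leq1$, \eqref{e:assume} yields
\begin{equation}\label{e:tail}
|Dg_j(y)|\leq m'e^{V_O+2\delta-2\tau_2}\big(1+e^{C_2}b\big).
\end{equation}

The map $F_j=\phi_j\circ T_{\lambda_j}\circ\Pi^{-1}$ is $4L$-bi-Lipschitz on $\Pi(P_i)$, and it sends $\Pi(x)$ to $y$. Hence the set $Z_j=F_j(\lambda_j\bZ^d\cap\Pi(P_i))$ is $\lambda_j'$-separated, where $\lambda_j'=\lambda_j/(4L)$. For large $j$, a point of $\lambda_j\bZ^d$ nearest to $\Pi(x)$ belongs to $\Pi(P_i)$. Thus
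\[
\dist(y,Z_j)\leq4L\lambda_j\dist\big(\Pi(x)/\lambda_j,\bZ^d\big),
\]
and so
\[
e^{C_2}b\leq\Big(\frac{C_3h_0\lambda_j'}{\dist(y,Z_j)}\Big)^{d+1}.
\]
By \eqref{e:tail}, Lemma \ref{l:holes} and \eqref{e:h0},
\[
|Dg|\leq m'e^{V_O+2\delta-\tau_2}\leq m'e^{V(\ell\circ g)+3\delta-\tau_2}\quad\text{a.e. on }O.
\]
Such balls $O$ cover $\phi(Q_i)$ and $\delta$ is arbitrary, so \eqref{e:goal} follows.
\end{proof}

\section{The proof of Theorem \ref{t:main}}\label{s:main}

We insert smaller and smaller blocks at a dense set of locations. The following lemma describes one insertion.

\begin{lemma}\label{l:insert}
Let $\Omega$ be a model domain, $X_0\in\pa\Omega$, $\cB$ a block, and $\delta>0$. Let $\ell$ be a continuous function on $\bR^{d+1}$ that equals $\log k_\Omega$ on $\pa\Omega$. For all small $\rho$ there is a model domain $\Omega'$, equal to $\Omega$ outside $B=B(X_0,2\rho)$, such that
\begin{enumerate}
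\item $\pa\Omega'\cap B$ contains a $2$-bi-Lipschitz image of $\rho(\pa\cB\cap\bB)$, and has area $O(\rho^d)$,
\item $\|u_{\Omega'}-u_\Omega\|_\infty\leq\delta$, and $|\log k_{\Omega'}-\ell|\leq\sup|\log k_\cB|+\delta$ on $\pa\Omega'$,
\item $\gamma_{\Omega'}(r)\leq\max\{\gamma_\Omega((1+\delta)r),\gamma(\cB)\}+\delta$ for all $r>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose orthonormal coordinates in which $X_0=0$ and, near this point, $\Omega=\{t>F(y)\}$ with $F(0)=0$ and $\nabla F(0)=0$. Let $\Xi(y,t)=(y,t+F(y))$. Define $\Omega'$ to be $\Xi(\rho\cB)$ inside $\Xi(\rho\bB)$ and $\Omega$ elsewhere. Since $D\Xi(0)$ is the identity, (1) holds.

For the rest, take sequences $\rho_j\to0$, $X_j\in\pa\Omega_j'$ and $r_j>0$, and pass to subsequences. The domains $(\Omega_j'-X_j)/\rho_j$ converge smoothly on compact sets. The limit is a translate of $\cB$ if $|X_j-X_0|/\rho_j$ is bounded, and a half-space otherwise. So (2) follows from Lemma \ref{l:stab}.

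If $r_j/\rho_j$ is bounded, the $C^1$ convergence of these blow-ups gives $\gamma_{\Omega_j'}(X_j,r_j)\leq\gamma(\cB)+o(1)$. Suppose that $r_j/\rho_j\to\infty$. The two domains differ only in a ball of radius $o(r_j)$, in which both boundaries have area $o(r_j^d)$. Taking $Y_j\in\pa\Omega$ with $|Y_j-X_j|\leq2\rho_j$, we get
\[
\gamma_{\Omega_j'}(X_j,r_j)\leq\gamma_\Omega(Y_j,r_j+10\rho_j)+o(1).
\]
These two estimates prove (3).
\end{proof}

Let $\eta=\min(\ve,1)/10$ and $\eta_i=2^{-i}\eta$. We may assume $\ve$ is small. By Theorem \ref{t:block} there are blocks $\cB_i$ with $\gamma(\cB_i)<\eta_i$ and $\sup|\log k_{\cB_i}|<\eta_i$, such that $\pa\cB_i\cap\bB$ has no $2i$-embedding. Let $(q_i)$ be a sequence in which every point of $\mathbb Q^{d+1}$ occurs infinitely often.

Start with $\Omega_0=\bH$ and $\ell_0=0$. Given $\Omega_{i-1}$ and $\ell_{i-1}$, let $X_i$ be a point of $\pa\Omega_{i-1}$ nearest to $q_i$. Obtain $\Omega_i$ from Lemma \ref{l:insert} by inserting $\cB_i$ at $X_i$, with $\delta=\eta_i$ and a small scale $\rho_i$. By Tietze's theorem, $\log k_{\Omega_i}$ has a continuous extension $\ell_i$ to $\bR^{d+1}$ with $\|\ell_i-\ell_{i-1}\|_\infty\leq2\eta_i$.

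Put $B_i=B(X_i,2\rho_i)$. The set $\pa\Omega_i\cap B_i$ has no $i$-embedding. Let $\tau_i\leq\rho_i/2$ be the number given for it by Corollary \ref{c:open}. We choose the scales so small that
\[
\rho_1\leq\tfrac1{10},\qquad\rho_{i+1}\leq\tau_i/5,\qquad\cH^d(\pa\Omega_i\triangle\pa\Omega_{i-1})\leq\eta_i.
\]
The Hausdorff distance between $\pa\Omega_i$ and $\pa\Omega_{i-1}$ is at most $4\rho_i$. Hence $\pa\Omega_i$ converges to a closed set $\Sigma$, and the Hausdorff distance between $\pa\Omega_i$ and $\Sigma$ is at most $\tau_i$. A point outside $\Sigma$ has a neighborhood that either lies in $\Omega_i$ for all large $i$, or misses $\Omega_i$ for all large $i$. Let $\Omega$ be the set of points of the first kind. It satisfies \eqref{e:slab}.

\medskip
{\bf The chord-arc condition.} Iterating Lemma \ref{l:insert}(3) gives
\begin{equation}\label{e:iter}
\gamma_{\Omega_i}(r)\leq\gamma_{\Omega_l}(2r)+2\eta_l\quad\text{for }i>l\geq0.
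\end{equation}
With $l=0$, this shows that the $\Omega_i$ are uniformly flat, and the flatness passes to the limit. In particular, $\Sigma$ is the boundary of both $\Omega$ and its exterior, and $\Omega$ is an NTA domain.

Next we identify the surface measure. Suppose that $Y\in\Sigma\setminus\pa\Omega_i$. Since $\dist(Y,\pa\Omega_l)\to0$, there is $l>i$ with $\dist(Y,\pa\Omega_l)<\dist(Y,\pa\Omega_{l-1})$. A point of $\pa\Omega_l$ nearest to $Y$ then lies in $B_l$, so $Y\in B(X_l,3\rho_l)$. Conversely, a point of $\pa\Omega_i$ that lies in no $B_l$ with $l>i$ belongs to $\Sigma$. Thus
\[
\Sigma\triangle\pa\Omega_i\subseteq\bigcup_{l>i}B(X_l,3\rho_l).
\]
As $\sum\rho_l^d<\infty$, it follows that $1_{\pa\Omega_i}\to1_\Sigma$ at $\cH^d$-almost every point. The differences of these functions are summable in $L^1(\cH^d)$, so $\cH^d(\Sigma\triangle\pa\Omega_i)\to0$.

The normals of $\Omega_i$ and $\Omega_{i-1}$ agree outside $B_i$, and the areas of both boundaries inside $B_i$ may be assumed summable, by Lemma \ref{l:insert}(1). So $\nabla1_{\Omega_i}$ converges in total variation. Its limit is $\nabla1_\Omega$, which therefore has the form $\nu\,\cH^d|_\Sigma$ with $|\nu|=1$. We can now pass to the limit in \eqref{e:iter} and obtain
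\[
\gamma_\Omega(r)\leq\gamma_{\Omega_l}(4r)+2\eta_l\quad\text{for all }l\geq0.
\]
Taking $l=0$ gives $\gamma(\Omega)\leq2\eta$. Each $\Omega_l$ is smooth and is flat near infinity, so letting $r\to0$ and then $l\to\infty$ shows that the constant vanishes. This proves (1).

\medskip
{\bf The Poisson kernel.} The functions $u_{\Omega_i}$ converge uniformly. The limit is continuous, harmonic in $\Omega$, zero outside $\Omega$, and differs from $t$ by a bounded function in $\Omega$. So it is $u_\Omega$. The $\ell_i$ converge uniformly to a continuous function $\ell$ with $|\ell|\leq2\eta$. Therefore
\[
\Delta u_\Omega=\lim_{i\to\infty}e^{\ell_i}\cH^d|_{\pa\Omega_i}=e^\ell\,\cH^d|_{\pa\Omega},
\]
which proves (2).

\medskip
{\bf Embeddings.} The closed $\tau_i$-neighborhood of $\pa\Omega\cap B(X_i,3\rho_i)$ contains $\pa\Omega_i\cap B_i$. So the former set has no $i$-embedding. By the choice of the $q_i$, every ball centered on $\pa\Omega$ contains $B(X_i,3\rho_i)$ for infinitely many $i$. This proves (3) and completes the proof of Theorem \ref{t:main}. \qed

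\begin{remark}
One can instead take $X_i=2^{-i}e_1$ and $\rho_i<2^{-i-4}$. The same proof then gives a domain satisfying (1) and (2) whose boundary is smooth away from the origin, and such that no neighborhood of the origin in $\pa\Omega$ has a bi-Lipschitz embedding into $\bR^d$.
\end{remark}

\section{The proof of Theorem \ref{t:graph}}\label{s:graph}

Let $D$ be the unit ball of $\bR^d$.

\begin{proposition}\label{p:graph}
For every $L\geq2$ and $0<\delta<1$ there is $f\in C_c^\infty(D)$ with $|\nabla f|\leq11L^2$ and $\|\nabla f\|_{\BMO}\leq C(d)\delta$ whose graph over $D$ has no $L$-embedding.
\end{proposition}

\begin{proof}
We add wrinkles in the $x_1$ direction at many scales. Before each one we remove a sparse family of holes, in which no further wrinkles are placed. The holes keep the $\BMO$ norm small, while Lemma \ref{l:holes} shows that they are of no use to a parameterization.

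\medskip
{\bf The construction.} Let $M=10L^2$, let $h>0$ be small, and put $\beta=\delta h^{d/2}$. Let $N$ be the least integer exceeding $4(M+2)^2/\beta^2$. Fix a smooth $\zeta:\bR\to[0,1]$ that equals $1$ on $[-M,M]$ and vanishes outside $[-M-1,M+1]$. The map
\[
S(p,\theta)=p+\beta\zeta(p)\cos\theta
\]
preserves the interval $|p|\leq M+2$. Define
\[
\Psi_0(p)=|p|,\qquad\Psi_{n+1}(p)=\frac1{2\pi}\int_0^{2\pi}\Psi_n(S(p,\theta))\,d\theta.
\]
Then $\Psi_N(0)=\mathbb E|Y_N|$ for the martingale $Y_0=0$, $Y_{n+1}=S(Y_n,\theta_n)$, where the angles $\theta_n$ are independent and uniform. We have
\[
\mathbb EY_{n+1}^2-\mathbb EY_n^2\geq\tfrac12\beta^2\,\mathbb P(|Y_n|\leq M),\qquad\mathbb EY_N^2\leq(M+2)^2.
\]
So $\mathbb P(|Y_n|\leq M)<1/2$ for some $n<N$. As $\mathbb E|Y_n|$ is nondecreasing,
\begin{equation}\label{e:Psi}
\Psi_N(0)\geq M/2.
\end{equation}

Let $\chi:\bR^d\to[0,1]$ be smooth and $\bZ^d$-periodic, equal to $0$ within distance $h/2$ of $\bZ^d$ and to $1$ at distance at least $h$ from it. Its mean is at most $1-ch^d$. Let $E_0=\frac12D$, and take $\chi_0\in C_c^\infty(D)$ with $0\leq\chi_0\leq1$ and $\chi_0=1$ on $E_0$. Starting from $p_0=0$ and $f_0=0$, define for $1\leq k\leq N$
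\begin{align*}
\chi_k(x)&=\chi_{k-1}(x)\chi(x/\mu_k),\\
E_k&=\{x\in E_{k-1}:\dist(x,\mu_k\bZ^d)>h\mu_k\},\\
p_k(t)&=S(p_{k-1}(t),t/\lambda_k),\\
f_k(x)&=f_{k-1}(x)+\beta\lambda_k\,\zeta(p_{k-1}(x_1))\sin(x_1/\lambda_k)\,\chi_k(x).
\end{align*}
The scales $\mu_1,\lambda_1,\dots,\mu_N,\lambda_N$ are chosen in this order. Each requirement below holds once the relevant scale is small enough in terms of the earlier ones. We take $f=f_N$.

Put $G_k(x)=(p_k-p_{k-1})(x_1)\chi_k(x)$ and $F_k=G_1+\dots+G_k$. Then $|G_k|\leq\beta\chi_k$. Since $\nabla f_k-\nabla f_{k-1}=G_ke_1+O(\lambda_k)$, we may require
\begin{equation}\label{e:F}
|\nabla f_k-F_ke_1|\leq\beta\quad\text{for all }k.
\end{equation}
The $\chi_k$ decrease with $k$, so summation by parts gives $|F_k|\leq M+2$. Hence $|\nabla f_k|\leq M+3\leq11L^2$. On $E_k$ we have $F_k=p_k(x_1)$.

\medskip
{\bf The $\BMO$ norm.} Put $r_0=\infty$. After choosing $\lambda_k$, pick $0<r_k<r_{k-1}$ such that $F_k$ oscillates by at most $\beta$ on balls of radius at most $r_k$. Write $\langle\cdot\rangle_B$ for the mean over a ball $B$. We require that, for all balls of radius at least $r_{i-1}$ and all $1\leq k<i$,
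\[
\langle\chi_i\rangle_B\leq(1-ch^d)\langle\chi_{i-1}\rangle_B+N^{-2},\qquad
|\langle G_i(F_{i-1}-F_k)\rangle_B|\leq\beta^2/N.
\]
This is possible because $\chi(x/\mu)$ and $\cos(x_1/\lambda)$ converge weakly-$*$ to their means, and the functions $1_{B\cap D}/|B|$ form a precompact subset of $L^1$.

Suppose the radius of $B$ lies in $(r_k,r_{k-1}]$, where $1\leq k\leq N$. The oscillation of $F_k=F_{k-1}+G_k$ on $B$ is at most $3\beta$, and
\[
\langle(F_N-F_k)^2\rangle_B\leq\beta^2\sum_{i>k}\big((1-ch^d)^{i-k}+N^{-1}\big)+2\beta^2\leq C\beta^2h^{-d}=C\delta^2.
\]
On balls of radius at most $r_N$, the oscillation of $F_N$ is at most $\beta$. Together with \eqref{e:F}, this gives $\|\nabla f\|_{\BMO}\leq C\delta$.

\medskip
{\bf Embeddings.} Let $\Gamma_k$ be the graph of $f_k$ over $D$. For an $L$-embedding with inverse $g=(g^1,\dots,g^{d+1})$, put $g'=(g^1,\dots,g^d)$. For an open set $E\subseteq D$ and a continuous $w:\bR\to[0,\infty)$, define
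\[
m(\Gamma,E,w)=\inf_\phi\ \esssup_{\{g'\in E\}}\ w(g^1)|\nabla g^1|,
\]
the infimum being over $L$-embeddings of $\Gamma$. If $\psi'=w$, the function inside the supremum is $|\nabla(\psi\circ g^1)|$. Let $w_k=\Psi_{N-k}\circ p_k$, so that $0\leq w_k\leq M+2$.

Put $\rho=L^3(M+4)^2h$, and let $C$ be the constant of Lemma \ref{l:holes}. Since $N\leq C(M,\delta)h^{-d}$ and $d'>d$, we can fix $h$ so small that $\rho<\rho_0$ and $(1+C\rho^{d'})^N\leq3/2$. The numbers
\[
a_k=(1+C\rho^{d'})^{-k}\frac{M}{3L},\qquad0\leq k\leq N,
\]
then all exceed $2L$. We claim that the scales can be chosen so that
\begin{equation}\label{e:ak}
m(\Gamma_k,E_k,w_k)>a_k.
\end{equation}
For $k=0$ the graph is flat, so $|\nabla g^1|\geq1/L$, and \eqref{e:ak} follows from \eqref{e:Psi}. Assume it holds for $k-1$.

First we show that $m(\Gamma_{k-1},E_k,w_{k-1})>a_k$ when $\mu_k$ is small. Otherwise, let $a>a_k$. There are scales $\mu^{(j)}\to0$ and $L$-embeddings $\phi_j$ of $\Gamma_{k-1}$ such that $q_j=\psi\circ g_j^1$, with $\psi'=w_{k-1}$, satisfies $|\nabla q_j|\leq a$ wherever $g_j'$ lies in the corresponding set $E_k$. Everywhere we have $|\nabla q_j|\leq(M+2)L$. The set
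\[
Z_j=\{\phi_j(x,f_{k-1}(x)):x\in\mu^{(j)}\bZ^d\cap D\}
\]
is $\mu^{(j)}/L$-separated. If $g_j'(y)\in E_{k-1}\setminus E_k$, then $\dist(y,Z_j)\leq L(M+4)h\mu^{(j)}$. By the choice of $\rho$, the bound \eqref{e:holes} therefore holds on $\{g_j'\in E_{k-1}\}$, with $m=a$ and separation $\mu^{(j)}/L$. Lemmas \ref{l:compact} and \ref{l:holes} give $m(\Gamma_{k-1},E_{k-1},w_{k-1})\leq a(1+C\rho^{d'})$. Letting $a\downarrow a_k$ contradicts the inductive hypothesis.

Now fix $\mu_k$ and let $\lambda_k\to0$. Then $f_k\to f_{k-1}$ uniformly. By the definition of $\Psi_n$, we also have $w_k\to w_{k-1}$ weakly-$*$, so their primitives converge locally uniformly. An upper bound for $|\nabla(\psi\circ g^1)|$ on a ball survives uniform limits. Hence Lemma \ref{l:compact} gives
\[
\liminf_{\lambda_k\to0}m(\Gamma_k,E_k,w_k)\geq m(\Gamma_{k-1},E_k,w_{k-1})>a_k,
\]
which proves \eqref{e:ak}.

Finally, suppose that $\Gamma_N$ has an $L$-embedding. Differentiate $g^{d+1}=f\circ g'$ and use \eqref{e:F}. Almost everywhere on $\{g'\in E_N\}$ we get
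\[
|p_N(g^1)||\nabla g^1|\leq|\nabla g^{d+1}|+\beta|Dg'|\leq2L.
\]
Since $w_N=|p_N|$ and $a_N>2L$, this contradicts \eqref{e:ak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:graph}]
Let $(q_i)$ be a sequence in which each point of $\mathbb Q^d$ occurs infinitely often, and let $H_0=0$. Given $H_{i-1}\in C_c^\infty(\bR^d)$, put $\Lambda_i=1+\operatorname{Lip}(H_{i-1})$. The shear $(x,t)\mapsto(x,t+H_{i-1}(x))$ is $\Lambda_i$-bi-Lipschitz. Take $f_i$ from Proposition \ref{p:graph} with $L=2i\Lambda_i$ and $\|\nabla f_i\|_{\BMO}<2^{-i-1}\ve$, and set
\[
H_i(x)=H_{i-1}(x)+\rho_if_i((x-q_i)/\rho_i).
\]
The graph of $H_i$ over $B(q_i,\rho_i)$ has no $i$-embedding.

Choose $\rho_i\to0$ so fast that $H_i$ converges uniformly and in $W^{1,2}$ to a function $f$, and so that $\|f-H_i\|_\infty$ is smaller than the number given by Corollary \ref{c:open} for that piece of graph. Then the graph of $f$ over $B(q_i,\rho_i)$ has no $i$-embedding, and every ball of $\bR^d$ contains $B(q_i,\rho_i)$ for infinitely many $i$. The smooth compactly supported fields $\nabla H_i$ converge to $\nabla f$ in $\BMO$. Hence $\nabla f\in\VMO$ and $\|\nabla f\|_{\BMO}<\ve$.
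\end{proof}

\section{Appendix}

\subsection{The proof of Lemma \ref{l:cell}}

We write down the Green function and take the domain to be its positivity set. All constants depend only on $d$. Let $\Lambda=A^{-1}\bZ^d$. For $t>0$ put
\[
H(y,t)=-\sum_{\xi\in A^T\bZ^d\setminus\{0\}}\frac{e^{-2\pi|\xi|t}}{2\pi|\xi|}\cos(2\pi\xi\cdot y).
\]
This function is harmonic and $\Lambda$-periodic in $y$, and it decays exponentially with its derivatives as $t\to\infty$. Let $P_t(y)=c_dt(|y|^2+t^2)^{-(d+1)/2}$ be the Poisson kernel of the half-space. By Poisson summation,
\[
\pa_tH+1=|\det A|^{-1}\sum_{z\in\Lambda}P_t(y-z).
\]
Write $\varrho=t+\dist(y,\Lambda)$. For $0<t\leq3$ this formula gives
\begin{equation}\label{e:H1}
|\pa_tH+1|\leq Ct\varrho^{-d-1},\qquad|\nabla_y\pa_tH|\leq C\varrho^{-d-1}.
\end{equation}
Integrating from height $3$ down to height $t$, and using $d\geq2$, we get
\begin{equation}\label{e:H2}
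|H|\leq C\varrho^{1-d},\qquad|\nabla H|\leq C\varrho^{-d}.
\end{equation}
In particular, $h^d|H|\leq Ch$ and $h^d|\nabla H|\leq C$ for all $t\geq h/2$.

For $t\geq-h/2$ define
\[
u(y,t)=t+sh^dH(y,t+h).
\]
If $s_*$ is small and $|s|\leq s_*$, then $\pa_tu\geq1/2$ and $u(y,-h/2)<0<u(y,h/2)$. The zero set of $u$ is thus a graph $t=\Phi(Ay)$, where $\Phi$ is $\bZ^d$-periodic and $|\Phi|\leq h/2$. By the implicit function theorem, $\Phi$ is smooth in $(A,s,\theta)$ and satisfies (1). Since $u-t$ is bounded, $u$ is the Green function with pole at infinity for the domain above this graph. So $K=|\nabla u|$ on the graph, and
\[
K^2=1+J,\qquad J=2sh^d\pa_tH+s^2h^{2d}|\nabla H|^2.
\]
Here $H$ is evaluated at heights between $h/2$ and $3h/2$. As $\dist(y,\Lambda)\geq\dist(Ay,\bZ^d)$, the bounds \eqref{e:H1} and \eqref{e:H2} give, with $b=b_h(Ay)$,
\[
h^d|\pa_tH+1|\leq Cb,\qquad h^{2d}|\nabla H|^2\leq Cb^{2d/(d+1)}\leq Cb.
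\]
Hence $|J|\leq C|s|$, $J^2\leq Cs^2b$ and $|J+2sh^d|\leq C|s|b$. Since $\log K=J/2+O(J^2)$, this proves (2).

For (3), suppose that $v$ is tangent to the graph everywhere. The bounded harmonic function $\pa_vu$ vanishes on the graph, so it vanishes above the graph. Letting $t\to\infty$ shows that $v$ is horizontal. If $s\neq0$, the Fourier series of $\pa_vH$ then gives $\xi\cdot v=0$ for every $\xi\in A^T\bZ^d$. Therefore $v=0$. \qed

\begin{thebibliography}{AHM20}

\bibitem[AC81]{AC81} H. W. Alt and L. A. Caffarelli, {\it Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).

\bibitem[Az16]{Az16} J. Azzam, {\it Sets of absolute continuity for harmonic measure in NTA domains}, Potential Anal. 45 (2016); arXiv:1410.2782.

\bibitem[AHM16]{AHM16} J. Azzam, S. Hofmann, J. M. Martell, S. Mayboroda, M. Mourgoglou, X. Tolsa, and A. Volberg, {\it Rectifiability of harmonic measure}, Geom. Funct. Anal. 26 (2016).

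\bibitem[AHM20]{AHM20} J. Azzam, S. Hofmann, J. M. Martell, M. Mourgoglou, and X. Tolsa, {\it Harmonic measure and quantitative connectivity: geometric characterization of the $L^p$-solvability of the Dirichlet problem}, Invent. Math. 222 (2020).

\bibitem[BZ22]{BZ22} Y. Bi and J. Zhou, {\it Bi-Lipschitz regularity of 2-varifolds with the critical Allard condition}, preprint (2022).

\bibitem[Bi07]{Bi07} C. J. Bishop, {\it An $A_1$ weight not comparable with any quasiconformal Jacobian}, In the tradition of Ahlfors--Bers IV, Contemp. Math. 432 (2007).

\bibitem[BK98]{BK98} D. Burago and B. Kleiner, {\it Separated nets in Euclidean space and Jacobians of biLipschitz maps}, Geom. Funct. Anal. 8 (1998).

\bibitem[DJ90]{DJ90} G. David and D. Jerison, {\it Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals}, Indiana Univ. Math. J. 39 (1990).

\bibitem[DT12]{DT12} G. David and T. Toro, {\it Reifenberg parameterizations for sets with holes}, Mem. Amer. Math. Soc. 215 (2012).

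\bibitem[HMT10]{HMT10} S. Hofmann, M. Mitrea, and M. Taylor, {\it Singular integrals and elliptic boundary problems on regular Semmes--Kenig--Toro domains}, Int. Math. Res. Not. (2010).

\bibitem[Je90]{Je90} D. Jerison, {\it Regularity of the Poisson kernel and free boundary problems}, Colloq. Math. 60/61 (1990).

\bibitem[JK82]{JK82} D. Jerison and C. Kenig, {\it Boundary behavior of harmonic functions in non-tangentially accessible domains}, Adv. Math. 46 (1982).

\bibitem[KT97]{KT97} C. Kenig and T. Toro, {\it Harmonic measure on locally flat domains}, Duke Math. J. 87 (1997).

\bibitem[KT99]{KT99} C. Kenig and T. Toro, {\it Free boundary regularity for harmonic measures and Poisson kernels}, Ann. of Math. 150 (1999).

\bibitem[KT03]{KT03} C. Kenig and T. Toro, {\it Poisson kernel characterization of Reifenberg flat chord arc domains}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003).

\bibitem[La02]{La02} T. Laakso, {\it Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\bR^n$}, Bull. London Math. Soc. 34 (2002).

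\bibitem[LV91]{LV91} J. L. Lewis and A. Vogel, {\it On pseudospheres}, Rev. Mat. Iberoamericana 7 (1991).

\bibitem[Mc98]{Mc98} C. T. McMullen, {\it Lipschitz maps and nets in Euclidean space}, Geom. Funct. Anal. 8 (1998).

\bibitem[MS95]{MS95} S. M\"uller and V. \v Sver\'ak, {\it On surfaces of finite total curvature}, J. Differential Geom. 42 (1995).

\bibitem[Se90]{Se90} S. Semmes, {\it Analysis vs. geometry on a class of rectifiable hypersurfaces in $\bR^n$}, Indiana Univ. Math. J. 39 (1990).

\bibitem[Se91a]{Se91a} S. Semmes, {\it Chord-arc surfaces with small constant. I}, Adv. Math. 85 (1991).

\bibitem[Se91b]{Se91b} S. Semmes, {\it Chord-arc surfaces with small constant. II. Good parameterizations}, Adv. Math. 88 (1991).

\bibitem[Se96]{Se96} S. Semmes, {\it On the nonexistence of bilipschitz parameterizations and geometric problems about $A_\infty$-weights}, Rev. Mat. Iberoamericana 12 (1996).

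\bibitem[Tol26]{Tol26} X. Tolsa, {\it Interactions between quantitative rectifiability, singular integrals, and boundary value problems for harmonic functions}, arXiv:2607.16457.

\bibitem[To94]{To94} T. Toro, {\it Surfaces with generalized second fundamental form in $L^2$ are Lipschitz manifolds}, J. Differential Geom. 39 (1994).

\bibitem[To95]{To95} T. Toro, {\it Geometric conditions and existence of bi-Lipschitz parameterizations}, Duke Math. J. 77 (1995).

\bibitem[Wo95]{Wo95} T. Wolff, {\it Counterexamples with harmonic gradients in $\bR^3$}, Essays on Fourier analysis in honor of Elias M. Stein, Princeton Univ. Press, 1995.

\bibitem[Wu86]{Wu86} J.-M. Wu, {\it On singularity of harmonic measure in space}, Pacific J. Math. 121 (1986).

\end{thebibliography}

\end{document}
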